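\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\G}{\Gamma}
\renewcommand{\O}{\Omega}
\newcommand{\Wb}{\overline{W}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\sm}{\smallsetminus}

\title{Divisible Convex Sets without Relative Hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct irreducible, non-symmetric divisible convex sets whose dividing groups are not hyperbolic relative to any collection of proper subgroups. The examples occur in dimension $4$, which is the smallest possible, and in dimension $5$. Their groups admit no non-elementary convergence action at all. They are obtained by bending a closed hyperbolic manifold along totally geodesic hypersurfaces that end on crossing submanifolds of codimension two. We show that this kind of bending yields a closed properly convex manifold in any dimension.
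\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An open set $\O\subset\RP^d$ is \emph{properly convex} if it is bounded and convex in some affine chart. It is \emph{divisible} if some discrete subgroup $\G$ of its projective automorphism group $\PGL(\O)$ acts on it cocompactly, and we then say that $\G$ \emph{divides} $\O$. The domain is \emph{irreducible} if the cone over it is not a direct sum of cones of smaller dimension. The classical irreducible examples are the \emph{symmetric} ones: the ellipsoid, and the projectivized cones of positive definite Hermitian matrices.

A basic problem is to understand which groups divide the remaining irreducible domains. By work of Benoist \cite{Ben04}, $\G$ is Gromov hyperbolic exactly when $\partial\O$ contains no segment. His analysis of dimension $3$ \cite{Ben06} shows that $\G$ is then always hyperbolic relative to virtually abelian subgroups. The same is true of the further examples in \cite{Ben06,BDL18,CLM20}, and Islam and Zimmer \cite{IZ23} asked whether it holds for every irreducible non-symmetric domain. Blayac and Viaggi \cite{BV25} showed that non-abelian peripheral subgroups must be allowed. Their groups are still relatively hyperbolic, as are, to our knowledge, all other examples in the literature. Our main result is that no choice of peripheral subgroups suffices.

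\begin{theorem}\label{t:main}
Let $d=4$ or $5$. There are uncountably many pairwise inequivalent irreducible, non-symmetric, properly convex domains $\O\subset\RP^d$, each divided by a Zariski dense group $\G$ that is not hyperbolic relative to any collection of proper subgroups. In fact, no finite index subgroup of $\G$ has a non-elementary convergence action.
\end{theorem}

By the results just mentioned, there is no such domain for $d\leqslant3$.

The comparison with non-positive curvature puts this in context. Zimmer \cite{Zim23} proved that an irreducible non-symmetric divisible domain has rank one, and Islam \cite{Isl} proved that the dividing group is then acylindrically hyperbolic. Among non-positively curved manifolds, rank one is strictly weaker than relative hyperbolicity, as graph manifolds show. Theorem \ref{t:main} says that it is strictly weaker for divisible convex sets too.

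The difference is visible in the boundary. When $\G$ is relatively hyperbolic, every segment of $\partial\O$ lies in a peripheral limit set, and collapsing these limit sets gives the Bowditch boundary \cite{Wei23,IZ22}. In our examples nothing survives the collapse of the segments.

\begin{corollary}\label{c:boundary}
If $\O$ is one of the domains of Theorem \ref{t:main}, then every continuous function $\partial\O\to\R$ that is constant on each segment of $\partial\O$ is constant.
\end{corollary}

Here is an outline of the construction. We start with a closed hyperbolic manifold $X$ containing $r$ \emph{books}. Each book consists of a totally geodesic \emph{binding} $\Sigma_i$ of codimension two, and of totally geodesic \emph{pages} leaving it at angles $\pi/4$ from one another. Different books may meet, provided that they do so orthogonally. We bend along all the pages, always in the same sense around the binding. If the bending is large enough, the complement of $\Sigma=\bigcup\Sigma_i$ becomes the interior of a compact projective manifold with corners $N$. Reflecting $N$ in its faces gives a closed projective manifold $M$, made of $2^r$ copies of $N$.

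\begin{theorem}\label{t:convex}
Let $X$ be a closed hyperbolic manifold, of any dimension, with a system of books. For every bending parameter $a>3+2\sqrt2$, the closed projective manifold $M$ is properly convex.
\end{theorem}

We apply this to two books that come from the right-angled $120$-cell. Where the bindings cross, their meridians generate a copy of $\ZZ^2$. In a convergence action this subgroup fixes a unique point. We use the pentagonal faces of the $120$-cell to show that larger and larger subgroups fix the same point, and finally that the whole group does.

The construction owes much to earlier work. Bending is due to Johnson and Millson \cite{JM87}. Ballas and Marquis \cite{BM20} showed that coherently oriented bendings accumulate and change the geometry of an end, and Bobb \cite{Bob19} bent along several orthogonal hypersurfaces at once. Kapovich \cite{Kap07} bent along hypersurfaces with a common boundary. The closest work is that of Blayac and Viaggi \cite{BV25}. They discovered that large bending blows up a codimension two locus to a totally geodesic boundary, and the case $r=1$ of Theorem \ref{t:convex} is essentially theirs. What is new here is that the bindings cross. To handle this we use Koszul's criterion, as Cooper, Long and Tillmann do in \cite{CLT18}, in place of a tiling argument. Complements of crossing surfaces related to the $120$-cell were studied in Riemannian geometry by Abresch and Schroeder \cite{AS92}. Our obstruction to relative hyperbolicity is of the type used in \cite{AAS07} and, for Coxeter groups, in \cite{Cap09,BHS17}.

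\begin{remark}
Crossing alone is not enough, since complements of sufficiently sparse arrangements have relatively hyperbolic fundamental group \cite{BH13}. The dimension is restricted only by the polyhedra used in Section \ref{s:examples}. We do not know whether Theorem \ref{t:main} holds for $d\geqslant6$.
\end{remark}

Section \ref{s:prelim} collects background on convexity, convergence groups and reflection groups. Section \ref{s:bending} defines books and builds $M$. Section \ref{s:convexity} proves Theorem \ref{t:convex}, and Section \ref{s:group} relates the fundamental group of $M$ to that of $X\sm\Sigma$. Section \ref{s:examples} gives the examples and proves Theorem \ref{t:main} and Corollary \ref{c:boundary}.

\section{Preliminaries}\label{s:prelim}

Throughout, $V=\R^{d+1}$ carries a quadratic form $q$ of signature $(d,1)$, with bilinear form $\langle\cdot,\cdot\rangle$, and $\HH^d$ is one sheet of $\{q=-1\}$.

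\subsection{Properly convex geometry}\label{s:pcg}

Let $\G$ divide $\O$. We use the following facts; see the survey \cite{Ben08}.
\begin{itemize}
\item The convex hull of any $\G$-orbit in $\O$ is $\O$. The domain is irreducible if and only if $\G$ is \emph{strongly irreducible}, meaning that all its finite index subgroups are irreducible on $V$ \cite{Vey70}.
\item If $\O$ is irreducible and symmetric, then $\G$ is virtually a uniform lattice in a simple Lie group.
\item If $\O$ is irreducible and not symmetric, then $\G$ is Zariski dense and $\PGL(\O)$ is discrete \cite{Ben03}.
\end{itemize}

A \emph{linear atlas} on a topological $d$-manifold $M$ is a family of maps $\Phi:U\to V$, defined on open sets covering $M$, with two properties. Each map $(m,t)\mapsto t\Phi(m)$ is an open embedding of $U\times\R^+$ in $V$, and any two of the maps $\Phi$ differ locally by an element of $\mathrm{GL}(V)$. A linear atlas makes $M\times\R^+$ an affine manifold and $M$ a projective manifold.

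By a \emph{multivalued function} we mean one whose local branches differ by constants. A function is \emph{strongly convex} if, locally, it remains convex after subtracting some positive definite quadratic form.

\begin{lemma}\label{l:koszul}
Let $M$ be a closed connected manifold with a linear atlas. Suppose that $k$ is a multivalued function on $M$ such that $H(m,t)=-\log t+k(m)$ is $C^1$ and strongly convex in the affine charts. Then $M$ is properly convex, that is, its developing map is a homeomorphism onto a properly convex domain.
\end{lemma}

\begin{proof}
Koszul's theorem \cite{Kos65} concerns a closed affine manifold with a smooth closed $1$-form whose covariant derivative is positive definite. It states that the developing map is a diffeomorphism onto an open convex set containing no complete line.

The function $H$ descends to a multivalued function on the closed affine manifold $M\times(\R^+/2^\ZZ)$, and we only need to smooth it. Take a finite cover by affine charts, a smooth partition of unity $(\chi_j)$, and branches $H_j$ with mollifications $H_j^\delta$. Put $H^\delta=H+\sum_j\chi_j(H_j^\delta-H_j)$. Near a given point we may adjust the constants so that $H_j=H$ for all $j$. Then $H^\delta=\sum_j\chi_jH_j^\delta$ is smooth, and
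$$D^2H^\delta=\sum_j\chi_jD^2H^\delta_j+\sum_j\big(2\,d\chi_j\cdot dH_j^\delta+H_j^\delta D^2\chi_j\big).$$
The first sum is positive definite, uniformly in $\delta$. The second tends to zero uniformly, since $H_j^\delta\to H$ in $C^1$ and $\sum_j\chi_j=1$. So Koszul's theorem applies to $dH^\delta$ for small $\delta$. The resulting convex set is a cone, and its projectivization is properly convex.
\end{proof}

\subsection{Convergence groups}

Let a countable group $G$ act on a compact metrizable space with at least three points. The action is a \emph{convergence action} if every sequence of distinct elements has a subsequence that converges to a constant $\omega$, locally uniformly on the complement of one point. The points $\omega$ that arise form the \emph{limit set}, which is non-empty if $G$ is infinite. The action is \emph{elementary} if the limit set has at most two points.

If there are exactly two limit points then $G$ is virtually cyclic. If the action is non-elementary then $G$ fixes no point and contains a non-abelian free group \cite{Tuk94}. A group that is hyperbolic relative to proper subgroups, and is not virtually cyclic, has a non-elementary convergence action on its Bowditch boundary \cite{Bow12}.

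We say that $G$ has \emph{property} (P) if it contains $\ZZ^2$ and none of its finite index subgroups has a non-elementary convergence action. Every convergence action of such a subgroup then has exactly one limit point.

\begin{lemma}\label{l:P}
The group $\ZZ^2$ has \textup{(P)}, and \textup{(P)} passes to finite index subgroups. Moreover, $G$ has \textup{(P)} in each of the following cases.
\begin{enumerate}
\item There is a non-empty, conjugation invariant family of subgroups with \textup{(P)}, any two of which are joined by a finite chain in the family whose consecutive terms have infinite intersection.
\item $G$ is generated by a subgroup $J$ with \textup{(P)} and by elements $s$ such that $J\cap sJs^{-1}$ is infinite. This includes the case of a normal subgroup $J$.
\item $G$ is an increasing union of subgroups with \textup{(P)}.
\end{enumerate}
\end{lemma}

\begin{proof}
The first sentence follows from the facts above. For (1), let a finite index subgroup $G'$ act as a convergence group. For each member $J$ of the family, $J\cap G'$ has a single limit point $\omega_J$. If $J_1\cap J_2$ is infinite then $J_1\cap J_2\cap G'$ has a limit point, so $\omega_{J_1}=\omega_{J_2}$. Hence $\omega_J$ does not depend on $J$. It is therefore fixed by $G'$, and the action is elementary. Cases (2) and (3) follow by applying (1) to all conjugates of the given subgroups.
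\end{proof}

\subsection{Reflection groups}

Let $\Pi\subset\HH^d$ be a locally finite convex polyhedron whose dihedral angles are submultiples of $\pi$. Let $S$ be its set of facets, which may be infinite. We use the same letter for a facet $s$ and for the reflection in it, and write $n_s$ for its inward unit normal. These reflections generate a discrete Coxeter group $\Wb$ with strict fundamental domain $\Pi$. A \emph{mirror} is the fixed hyperplane of a reflection. The mirrors of two facets meet only if the facets do, and $\langle n_s,n_t\rangle\leqslant0$ for $s\neq t$.

For $T\subset S$ let $\Wb_T$ be the subgroup generated by $T$, so that $\Wb_T\cap S=T$. We need two standard facts \cite{Vin71,Vin85}.
\begin{itemize}
\item[(R1)] The set $Q=\Wb_T\Pi$ is a convex polyhedron, bounded by the $\Wb_T$-translates of the mirrors of $S\sm T$. If a mirror of $\Wb$ meets the interior of $Q$, then its reflection belongs to $\Wb_T$.
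\item[(R2)] If $v\in V$ satisfies $\langle v,n_t\rangle\geqslant0$ for all $t\in T$, then the stabilizer of $v$ in $\Wb_T$ is generated by the elements of $T$ that fix $v$.
\end{itemize}

\section{Bending}\label{s:bending}

\subsection{Books}\label{s:books}

Let $e_j=(\cos\frac{j\pi}4,\sin\frac{j\pi}4)$ for $j\in\ZZ$, and let $\Rc\subset\R^2$ be the union of the eight closed rays spanned by these vectors.

Let $X$ be a closed connected hyperbolic $d$-manifold. A \emph{system of books} in $X$ is a family of continuous maps $u_1,\dots,u_r:X\to\R^2$, each vanishing somewhere, with the following local form. Every $p\in X$ is the center of a ball $O_p$, which we identify with a ball in $\HH^d$, for which there is an orthogonal decomposition
\begin{equation}\label{e:dec}
V=V_0\oplus V_1\oplus\dots\oplus V_r,\qquad p\in V_0.
\end{equation}
Writing points of $O_p$ as $v=v_0+\dots+v_r$, we require each index $i\geqslant1$ to have one of three \emph{types} at $p$:
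\begin{itemize}
\item[(0)] $V_i=0$, and $u_i(O_p)$ misses $\Rc$.
\item[(1)] $V_i$ is identified isometrically with $\R$. The point $u_i(p)$ lies on one open ray of $\Rc$, and $u_i(O_p)$ misses the rest of $\Rc$. The angle from $u_i(p)$ to $u_i(v)$ has the same sign as $v_i$.
\item[(2)] $V_i$ is identified isometrically with $\R^2$, and $u_i(v)=v_i$.
\end{itemize}
The \emph{binding} of the $i$-th book is $\Sigma_i=u_i^{-1}(0)$, and its \emph{pages} are the preimages of the eight open rays. We put $\Sigma=\bigcup_i\Sigma_i$. A \emph{chamber} is a component of the complement of all the pages and bindings.

\subsection{Bending at the level of the normal plane}

Fix $a>3+2\sqrt2$. The polynomial
$$\mu^2-\tfrac{1+a}{\sqrt2}\,\mu+a$$
has two distinct positive roots. Their product is $a>1$ and the polynomial is positive at $1$, so the roots satisfy $\lambda>\nu>1$. Let $g=\mathrm{diag}(\lambda,\nu)$ and $w_j=(\lambda^j,\nu^j)$.

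Let $L_j$ be the linear map taking $e_j,e_{j+1}$ to $w_j,w_{j+1}$. The unit vector normal to $e_j$ is $e_{j+2}=\sqrt2e_{j+1}-e_j=e_j-\sqrt2e_{j-1}$. Since $\sqrt2w_{j+1}-w_j=a(w_j-\sqrt2w_{j-1})$, we have
\begin{equation}\label{e:bend}
L_je_j=L_{j-1}e_j,\qquad L_je_{j+2}=a\,L_{j-1}e_{j+2}.
\end{equation}
Thus the maps $L_j$ develop the punctured plane, bent by the factor $a$ along each ray. The image does not wind around the origin: the sectors $C_j$ spanned by $w_j$ and $w_{j+1}$, with the origin removed, tile the open quadrant. They converge to the $x$-axis as $j\to+\infty$.

We add this axis and reflect in it. On the half-plane $\widetilde E=\{(x,y)\mid x>0\}$ define $\beta:\widetilde E\to\R^2$ by
$$\beta=L_j^{-1}\text{ on }C_j,\qquad\beta(x,-y)=\beta(x,y),\qquad\beta(x,0)=0.$$
If $\varrho$ is the rotation by $\pi/4$, then $L_j=g^jL_0\varrho^{-j}$ and $\beta\circ g=\varrho\circ\beta$. So $\beta$ descends to the cylinder $E=\widetilde E/\langle g^8\rangle$. We also define $b:\R\to\R$ by $b(y)=y$ for $y\leqslant0$ and $b(y)=y/a$ for $y\geqslant0$.

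Recall that a function is $C^{1,1}$ if its differential is locally Lipschitz. Statements about the Hessian of such a function are understood almost everywhere.

\begin{lemma}\label{l:beta}
The map $\beta:E\to\R^2$ is continuous and proper, and it takes each component of $E\sm\{y=0\}$ homeomorphically onto $\R^2\sm\{0\}$. The function $f=|\beta|^2$ is $C^{1,1}$ on $\widetilde E$. Its differential and its Hessian tend to zero at every point of the axis $\{y=0\}$.
\end{lemma}

\begin{proof}
Since $\lambda,\nu>1$, we have $L_j^{-1}\to0$ as $j\to+\infty$ and $L_j\to0$ as $j\to-\infty$. The first limit gives continuity along the axis and the last assertion. The second shows that $|\beta|\to\infty$ as $|y|\to\infty$ in the fundamental domain $1\leqslant x\leqslant\lambda^8$, so $\beta$ is proper. The sectors $C_0,\dots,C_7$ map in order to the eight sectors bounded by $\Rc$, which gives the homeomorphism.

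Near the ray spanned by $w_j$, equation \eqref{e:bend} gives
\begin{equation}\label{e:ray}
\beta\big(L_{j-1}(x'e_j+y'e_{j+2})\big)=x'e_j+b(y')e_{j+2}.
\end{equation}
There $f=x'^2+b(y')^2$, which is $C^1$. So $f$ is $C^1$ on $\widetilde E$. It is quadratic on each sector, with locally bounded Hessian, and hence is $C^{1,1}$.
\end{proof}

\subsection{Bending at the level of projective structures}

Given a system of books, define
$$M=\{(v,z_1,\dots,z_r)\in X\times E^r\mid u_i(v)=\beta(z_i)\text{ for all }i\},$$
and let $\mathrm{pr}:M\to X$ be the projection. The space $M$ is compact because $\beta$ is proper.

Fix $p\in X$ with its decomposition \eqref{e:dec}. Near any point of $\mathrm{pr}^{-1}(O_p)$, choose a continuous lift $\tilde z_i\in\widetilde E\subset\R^2=V_i$ of $z_i$ for each index of type (2). Define a \emph{$p$-chart} by
$$\Phi(v,z)=v_0+\sum_{\text{type (1)}}b^{-1}(v_i)+\sum_{\text{type (2)}}\tilde z_i\ \in V.$$
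In the other direction, for $\psi=\psi_0+\dots+\psi_r$ with $\psi_i\in\widetilde E$ for all $i$ of type (2), put
$$\Psi(\psi)=\psi_0+\sum_{\text{type (1)}}b(\psi_i)+\sum_{\text{type (2)}}\beta(\psi_i).$$
Then $\Psi(\Phi(v,z))=v$.

\begin{lemma}\label{l:atlas}
These charts form a linear atlas on $M$.
\end{lemma}

\begin{proof}
If $i$ has type (0) or (1), then $z_i$ is locally a continuous function of $v$, by Lemma \ref{l:beta}. Hence $\Phi$ is a homeomorphism onto an open subset of $\Psi^{-1}(\HH^d)$. Since $\Psi$ is continuous and positively homogeneous, $(m,t)\mapsto t\Phi(m)$ is an open embedding.

For compatibility it is enough to compare, near a point $m$ with $p'=\mathrm{pr}(m)\in O_p$, a $p$-chart $\Phi$ with a $p'$-chart $\Phi'$. Changing the identification of a ball of $X$ with a ball of $\HH^d$ changes a chart by an element of $\mathrm O(q)$. So we may use the same identification for both.

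The decomposition at $p'$ is determined by the maps $u_i$. It is obtained from the one at $p$ by moving a subspace of each $V_i$ into $V_0$. We compare the components $\Phi_i$ and $\Phi_i'$ in the decomposition at $p$. They agree for $i=0$. For $i\geqslant1$ there are three cases.
\begin{itemize}
\item If $i$ has the same type at $p$ and $p'$, the components agree or differ by a power of $g^8$.
\item If the type drops to (0), then $\Phi_i'$ is $b(\Phi_i)$ or $\beta(\Phi_i)$, and this map is linear and invertible near $\Phi_i(m)$.
\item If the type drops from (2) to (1), then \eqref{e:ray} gives $\Phi_i=L_{j-1}\Phi'_i$ for some $j$, up to the reflection $y\mapsto-y$.
\end{itemize}
Thus the transition map is linear and preserves each $V_i$.
\end{proof}

Let $Z_i=\mathrm{pr}^{-1}(\Sigma_i)$, and write $z_i=(x_i,y_i)$. In the charts, $Z_i$ is the hyperplane $y_i=0$. The subset $N$ on which all $y_i\geqslant0$ is a compact manifold with corners, and $\mathrm{pr}$ identifies its interior with $X\sm\Sigma$. In particular $N$ is connected. The manifold $M$ is the union of the $2^r$ copies of $N$ obtained by changing the signs of the $y_i$. It is connected because no $\Sigma_i$ is empty.

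Starting from a point of $Z_i$, let $z_i$ run once around the circle $\{y=0\}\subset E$, keeping the other coordinates fixed. We call this loop a \emph{meridian}. Its holonomy is $g^{\pm8}$ on $V_i$ and the identity on the other summands.

\section{Convexity}\label{s:convexity}

In this section we prove Theorem \ref{t:convex} by means of Lemma \ref{l:koszul}. The function $-\log t$ is convex, but it degenerates along the hypersurfaces $Z_i$. We correct it with a multivalued function.

In a $p$-chart we use the affine coordinate $\psi=t\Phi(m)$ on $M\times\R^+$. Then
\begin{equation}\label{e:t}
-t^2=q(\Psi(\psi))=q(\psi_0)+\sum_{\text{type (1)}}b(\psi_i)^2+\sum_{\text{type (2)}}f(\psi_i),
\end{equation}
so $t$ is $C^{1,1}$. For $m$ in the chart, let $K_m$ be the sum of the $V_i$ for which $m\in Z_i$. By the proof of Lemma \ref{l:atlas}, the transition maps respect this subspace. We write $\xi=\xi'+\xi''$, where $\xi'\in K_m$ and $\xi''$ lies in the sum of the other summands. We also fix a Euclidean norm on $V$.

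\subsection{The Hessian of the radial function}

\begin{lemma}\label{l:h}
Let $h=-\log t$ and $m\in M$. There is $c_0>0$ such that $D^2h(\xi)\geqslant c_0|\xi''|^2$ on a neighborhood of $(m,1)$.
\end{lemma}

\begin{proof}
Use a $p$-chart with $p=\mathrm{pr}(m)$, so that $K_m$ is the sum of the summands of type (2). The map $\Psi$ is linear near almost every point. At such a point put $v=\Psi(\psi)/t\in\HH^d$ and $\zeta=d\Psi(\xi)$. Differentiating $h=-\frac12\log(-q\circ\Psi)$ twice gives
$$D^2h(\xi)=t^{-2}\big(q(\zeta)+2\langle v,\zeta\rangle^2\big).$$
This is a positive definite form in $\zeta$, uniformly for $(v,t)$ near $(p,1)$. The map $d\Psi$ preserves each summand. It is the identity on $V_0$, and multiplication by $1$ or $1/a$ on the summands of type (1). The lemma follows.
\end{proof}

\subsection{The correction term}

Call a function \emph{tame} at a point $(m,t)$ if it is $C^{1,1}$ near that point, and the restrictions to $K_m$ of its differential and its Hessian both tend to zero there. By the chain rule, a smooth function of finitely many tame functions is tame. We regard functions on $M$, or on $X$, as functions on $M\times\R^+$.

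In a $p$-chart, a $C^{1,1}$ function of $\psi_i$ alone is tame wherever $V_i$ is not a summand of $K_m$. For $i$ of type (2), the function $f(\psi_i)$ is also tame along $Z_i$, by Lemma \ref{l:beta}. So by \eqref{e:t} the function $t$ is tame everywhere.

\begin{lemma}\label{l:partition}
There is a finite partition of unity $(\chi_p)$ on $X$ such that each $\chi_p$ has compact support in $O_p$ and is tame everywhere.
\end{lemma}

\begin{proof}
The continuous function
$$|v_0-p|^2+\sum_{\text{type (1)}}b^{-1}(v_i)^2+\sum_{\text{type (2)}}q(v_i)$$
on $O_p$ vanishes only at $p$. In a $p$-chart its terms are $|\psi_0/t-p|^2$, $(\psi_i/t)^2$ and $f(\psi_i)/t^2$, so it is tame. Composing it with a smooth cutoff gives a non-negative tame function, positive at $p$ and compactly supported in $O_p$. Choose finitely many of these whose sum is positive on $X$, and divide by the sum.
\end{proof}

\begin{lemma}\label{l:k}
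There is a multivalued function $k$ on $M$, of class $C^{1,1}$ in the affine charts, with the following property. For each $m\in M$, the restriction of $D^2k$ to $K_m$ tends to a positive definite form at $(m,1)$.
\end{lemma}

\begin{proof}
Let $\eta=\log\nu/\log\lambda$, and define on $\widetilde E$
$$\kappa(x,y)=-\log x+x^{-2\eta}y^2.$$
Then $\kappa\circ g=\kappa-\log\lambda$. The Hessian of $\kappa$ at $(x,0)$ is $\mathrm{diag}(x^{-2},2x^{-2\eta})$, which is positive definite.

Fix $i$, and let $M_i\to M$ be the pullback of the covering $\widetilde E\to E$ by $z_i$. Call a function on $M_i$ equivariant if the deck transformation $g^8$ subtracts $8\log\lambda$ from it. For each $p$ in the partition of unity we choose an equivariant function $\kappa_p$ over $\mathrm{pr}^{-1}(O_p)$.

If $p\in\Sigma_i$, we take $\kappa_p=\kappa(\tilde z_i)$. If $p\notin\Sigma_i$, then $y_i\neq0$ over $O_p$. For each sign of $y_i$, the map $z_i$ factors through the ball $O_p$, so the covering is trivial there. In this case we take $\kappa_p$ locally constant.

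The sum $k_i=\sum_p\chi_p\kappa_p$ is equivariant, so it is a multivalued function on $M$. In a $p$-chart with $p\in\Sigma_i$ we have $\kappa_p=\kappa(\psi_i/t)$, which is tame off $Z_i$. Hence $k_i$ is tame off $Z_i$.

Near a point $m\in Z_i$ only the terms with $p\in\Sigma_i$ contribute, so $k_i=\kappa(\psi_i/t)$ there. Since $t$ is tame, the restriction of $D^2k_i$ to $K_m$ tends at $(m,1)$ to the form $\xi\mapsto D^2_{\tilde z_i}\kappa(\xi_i)$. Therefore $k=\sum_ik_i$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:convex}]
Let $m\in M$. The Hessian of $k$ is bounded near $(m,1)$. By Lemma \ref{l:k} and the Cauchy--Schwarz inequality, there are $c_1,c_2>0$ such that
$$D^2k(\xi)\geqslant c_1|\xi'|^2-c_2|\xi''|^2$$
near this point. By Lemma \ref{l:h}, the function $h+\varepsilon k$ is then strongly convex for all $0<\varepsilon<c_0/c_2$, on a neighborhood of $(m,1)$ that does not depend on $\varepsilon$. Since $M$ is compact, one value of $\varepsilon$ works along all of $M\times\{1\}$. Scaling $t$ is an affine map that changes $h+\varepsilon k$ by a constant, so this function is strongly convex everywhere. Lemma \ref{l:koszul} completes the proof.
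\end{proof}

\section{Fundamental groups of manifolds arising from bending}\label{s:group}

By Theorem \ref{t:convex} we can write $M=\O/\G$ with $\G\cong\pi_1(M)$. We now reduce the properties in Theorem \ref{t:main} to properties of the books.

\begin{proposition}\label{p:double}
If $\pi_1(X\sm\Sigma)$ has \textup{(P)}, then so does $\G$.
\end{proposition}

\begin{proof}
Replacing each $y_i$ by $|y_i|$ retracts $M$ onto $N$, and the other copies of $N$ are retracts in the same way. Call a component of the preimage in $\O$ of one of these copies a \emph{tile}. The stabilizer of a tile is isomorphic to $\pi_1(N)=\pi_1(X\sm\Sigma)$, so it has (P).

Suppose that two tiles are adjacent along a lift of $Z_i$. A meridian through the image of a common point lies in both of the corresponding copies of $N$, and it has infinite order. So the two stabilizers have infinite intersection. Any two tiles are joined by a chain of adjacent ones, and Lemma \ref{l:P}(1) applies.
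\end{proof}

\begin{proposition}\label{p:irreducible}
Suppose that $\G$ contains $\ZZ^2$, and that the hyperbolic holonomy group of some chamber has a limit set that spans $V$. Then $\O$ is irreducible and not symmetric. Consequently $\G$ is Zariski dense and $\PGL(\O)$ is discrete.
\end{proposition}

\begin{proof}
Over a chamber every index has type (0), so the charts of $M$ are the hyperbolic ones. Hence $\G$ contains a conjugate of the holonomy group $J$ of the chamber. As in \cite{BM20}, we check that $J$ is strongly irreducible. Let $U\neq0$ be a subspace preserved by a finite index subgroup. The repelling fixed points of its loxodromic elements are dense in the limit set, so one of them is not orthogonal to $U$. Then $U$ contains the corresponding attracting point, and hence the whole limit set. So $U=V$, and $\O$ is irreducible.

The map $z_1:M\to E$ induces a surjection $\G\to\ZZ$. A uniform lattice in a simple Lie group of rank one contains no $\ZZ^2$, and a lattice in a simple Lie group of higher rank has finite abelianization. So $\O$ is not symmetric.
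\end{proof}

\section{Examples}\label{s:examples}

In this section $d=4$ or $5$. We construct a system of two books that satisfies the hypotheses of Propositions \ref{p:double} and \ref{p:irreducible}. For $d=4$, the polyhedron $\Pi$ below is simply a quarter of the right-angled $120$-cell.

\subsection{Two right-angled polyhedra}

Consider the linear Coxeter diagram
$$s_0\overset{5}{\text{---}}s_1\text{---}\cdots\text{---}s_{d-1}\overset{4}{\text{---}}s_d,$$
in which unmarked edges have label $3$. For $d=4$ it is the diagram of a compact simplex $\Delta\subset\HH^4$. For $d=5$ there is a compact prism $\Delta\subset\HH^5$ with these facets and one more facet $c$, orthogonal to $s_0,\dots,s_4$ and ultraparallel to $s_5$; see \cite{Kapl74,Vin85}.

Let $B=\langle s_0,\dots,s_{d-1}\rangle$ and $Y=B\Delta$. The facets of $\Delta$ not among the generators of $B$ meet those generators at angles $\pi/2$ or $\pi/4$, so $Y$ is a right-angled convex polyhedron. The reflection group of $\Delta$ is $W_Y\rtimes B$, where $W_Y$ is the reflection group of $Y$.

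If $d=4$, then $B$ is the finite group of type $H_4$ and $Y$ is the right-angled $120$-cell. If $d=5$, then $B$ acts cocompactly on the hyperplane $c$, and $Y$ is bounded by this hyperplane and by infinitely many right-angled $120$-cells. In both cases we call the facets of $Y$ other than $c$ its \emph{cells}, and we let $\delta$ be their diameter.

The vertices of $Y$ form the $B$-orbit of $o=s_1\cap\dots\cap s_d$. The vertex $s_0o$ is adjacent to $o$, and $B$ is generated by $s_0$ and the stabilizer of $o$. So the $1$-skeleton of $Y$ is connected. Any two edges at a vertex lie in a common cell, where they span a right-angled pentagon.

We choose orthonormal coordinates $\theta_1,\dots,\theta_d$ on $T_o\HH^d$ in which $Y$ is the positive orthant and $\Delta$ is given by $\theta_1\geqslant\dots\geqslant\theta_d\geqslant0$. The mirrors of $s_1$ and $s_3$ are then $\theta_1=\theta_2$ and $\theta_3=\theta_4$.

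\begin{lemma}\label{l:families}
There are disjoint families $R_1\ni s_1$ and $R_2\ni s_3$ of mirrors of $B$ with the following properties.
\begin{enumerate}
\item Each family is invariant under a finite index subgroup $B'\subset B$ that contains the reflections in $R=R_1\cup R_2$.
\item Two distinct mirrors of $R$ at distance at most $2\delta$ lie in different families and are orthogonal.
\end{enumerate}
\end{lemma}

\begin{proof}
For $d=4$ take $R_1=\{s_1\}$, $R_2=\{s_3\}$ and $B'=\langle s_1,s_3\rangle$.

For $d=5$ let $\alpha_0,\dots,\alpha_4$ be the simple roots of $B$, normalized by $q(\alpha_j)=2$. Their inner products lie in $\mathcal O=\ZZ[2\cos\frac\pi5]$, so $B$ preserves $\Xi=\bigoplus\mathcal O\alpha_j$. The Galois conjugate of their Gram matrix is positive definite: it contains the Cartan matrix of type $A_4$, and its determinant is $10-16\cos^2\frac{3\pi}5>0$.

Fix a large integer $\ell$. Let $R_1$ and $R_2$ consist of the mirrors of the roots congruent modulo $\ell\Xi$ to $\alpha_1$ and to $\alpha_3$ respectively. Let $B'$ be the subgroup that fixes each of these two classes up to sign. Since $\alpha_1\perp\alpha_3$, property (1) holds.

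Suppose that $\alpha\equiv\alpha_i$ and $\alpha'\equiv\alpha_j$, with $i,j\in\{1,3\}$, have mirrors at distance at most $2\delta$. The number $\langle\alpha,\alpha'\rangle-\langle\alpha_i,\alpha_j\rangle$ lies in $\ell\mathcal O$. Its absolute value is at most $2\cosh2\delta+2$, and that of its conjugate is at most $4$. Its norm is an integer multiple of $\ell^2$, so it vanishes if $\ell$ is large. If $i\neq j$, the mirrors are therefore orthogonal. If $i=j$, then $q(\alpha-\alpha')=0$, and $\alpha=\alpha'$ because the conjugate form is definite.
\end{proof}

Let $B_R$ be the group generated by the reflections in $R$. Let $\Pi$ be the closure of the component of $Y\sm\bigcup R$ that contains the interior of $\Delta$. It is the fundamental polyhedron of the reflection group $\Wb=W_Y\rtimes B_R$. This group is normal in the uniform lattice $\Lambda=W_Y\rtimes B'$. Hence $\Lambda=\Wb\rtimes A$, where $A\subset B'$ is the stabilizer of $\Pi$.

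If a mirror of $B$ meets a cell, then its reflection either preserves that cell or takes it to an adjacent one. So the angle between them is $\pi/2$ or $\pi/4$. Give the label $i^+$ to the facets of $\Pi$ that lie in mirrors of $R_i$. Give the label $i^-$ to the facets that meet a facet labelled $i^+$ at angle $\pi/4$; these lie in cells. The group $A$ preserves the labels.

\begin{lemma}\label{l:labels}
Each facet of $\Pi$ has at most one label, and distinct facets with the same label are disjoint. Two facets that meet do so at angle $\pi/4$ if their labels are $i^+$ and $i^-$ for some $i$, and orthogonally otherwise.
\end{lemma}

\begin{proof}
No facet can make the angle $\pi/4$ with two mutually orthogonal facets. Otherwise the three reflections would generate the Euclidean $(2,4,4)$ triangle group, whereas $\Lambda$ contains no $\ZZ^2$.

By Lemma \ref{l:families}(2), a facet labelled $i^-$ meets exactly one facet labelled $i^+$, which we call its partner. If a facet had both labels $1^-$ and $2^-$, its two partners would be orthogonal. If two facets labelled $i^-$ met, they would be orthogonal and have the same partner. Both situations have just been excluded. The remaining assertions follow from Lemma \ref{l:families}(2) and the definition of the labels.
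\end{proof}

By Lemma \ref{l:families}(2), $s_1$ and $s_3$ are the only mirrors of $R$ within $2\delta$ of $o$. So all four labels occur at $o$, on the facets
\begin{equation}\label{e:seed}
\theta_1=\theta_2,\qquad\theta_2=0,\qquad\theta_3=\theta_4,\qquad\theta_4=0.
\end{equation}

\subsection{A system of two books}

Let $\Theta\subset\R^2$ be the closed sector spanned by $e_0$ and $e_1$. Let $D$ be the dihedral group of order $8$ generated by the reflections in the lines $\R e_0$ and $\R e_1$. Send the facets labelled $i^+$ to the first reflection and those labelled $i^-$ to the second. Send all other facets, and the group $A$, to the identity. By Lemma \ref{l:labels} this defines a homomorphism $\phi_i:\Lambda\to D$.

For $v\in\Pi$ let $\rho_i^\pm(v)$ be the minimum of $\langle v,n_s\rangle$ over the facets $s$ labelled $i^\pm$. These functions are continuous, non-negative and $A$-invariant, and each vanishes exactly on the corresponding facets. Let $u_i(v)$ be the point of $\Theta$ at distance $\rho_i^+(v)$ from $\R e_0$ and at distance $\rho_i^-(v)$ from $\R e_1$. The formula $u_i(\gamma v)=\phi_i(\gamma)u_i(v)$ extends $u_i$ to a well defined continuous map $\HH^d\to\R^2$.

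Choose a torsion-free finite index subgroup $\Lambda_0$ of $\ker\phi_1\cap\ker\phi_2$, and let $X=\HH^d/\Lambda_0$.

\begin{lemma}
The maps $u_1,u_2$ descend to a system of books in $X$.
\end{lemma}

\begin{proof}
Both maps vanish at $o$. Since $D$ preserves $\Rc$, it is enough to check the local form at a point $p\in\Pi$. Let $V_i$ be spanned by the normals of the facets through $p$ that are labelled $i^+$ or $i^-$. By Lemma \ref{l:labels} there is at most one such facet for each label, and the other facets through $p$ have normals orthogonal to $V_i$. In particular $V_1\perp V_2$, and we let $V_0$ be the orthogonal complement of their sum.

If $V_i=0$, then $u_i(p)$ is interior to $\Theta$, and $i$ has type (0).

If $\dim V_i=1$, then $u_i(p)$ lies on an open side of $\Theta$. Near $p$, the map $u_i$ sends the mirror of the facet to that side, and the two half-spaces to the two adjacent open sectors. So $i$ has type (1).

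If $\dim V_i=2$, identify $V_i$ with $\R^2$ by matching the two inward normals with those of $\Theta$. Then $u_i(v)=v_i$ for $v\in\Pi$ near $p$. The stabilizer of $p$ in $\Wb$ acts on $V_i$ through $\phi_i$, so the same formula holds on a whole neighborhood of $p$. So $i$ has type (2).
\end{proof}

\begin{lemma}\label{l:chamber}
The holonomy group of some chamber has a limit set that spans $V$.
\end{lemma}

\begin{proof}
Let $J$ be generated by the reflections in the unlabelled facets of $\Pi$. Remove the labelled facets from $\Pi$. The $J$-orbit of what remains is connected and misses all pages and bindings. So $J\cap\Lambda_0$ lies in the holonomy group of a chamber, and it suffices to consider $J$. If two unlabelled facets are ultraparallel, then the fixed points of the product of their reflections span the same plane as their normals. We find enough such pairs.

Let $d=4$. Seen from the center of $Y$, the cells lie in the directions of the roots of $H_4$, and adjacent cells have directions at angle $\pi/5$. The roots of $s_1$ and $s_3$ that point into $\Pi$ extend to an orthogonal basis of roots $\epsilon_1,\dots,\epsilon_4$. The six cells in the directions $\epsilon_1,\epsilon_2,\pm\epsilon_3,\pm\epsilon_4$ give facets of $\Pi$. Each is orthogonal to or disjoint from each of $s_1$ and $s_3$, so they are unlabelled. They are pairwise ultraparallel, and their normals span $V$.

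Let $d=5$. The cell $Y'$ given by $\theta_5=0$ is a $120$-cell preserved by $s_1$ and $s_3$. Choose six of its facets as above, and take the six cells of $Y$ that meet $Y'$ along them. These cells lie within $2\delta$ of $o$, so they meet no other mirror of $R$. They therefore give unlabelled, pairwise ultraparallel facets of $\Pi$, whose normals span the linear hull of $Y'$. Finally, $Y'$ and $c$ give an ultraparallel pair of unlabelled facets, which supplies the normal of $Y'$.
\end{proof}

\subsection{The complement of the bindings}

Let $S$ be the set of facets of $\Pi$. Let $W$ be the right-angled Coxeter group on $S$ obtained from $\Wb$ by deleting the relations $(st)^4=1$ that come from the angles $\pi/4$. Two distinct generators commute in $W$ exactly when they commute in $\Wb$. Otherwise their product has infinite order in $W$.

\begin{lemma}\label{l:pi1}
The group $\pi_1(X\sm\Sigma)$ is a finite index subgroup of $W\rtimes A$.
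\end{lemma}

\begin{proof}
Let $\Pi^\circ$ be $\Pi$ with its codimension two faces of angle $\pi/4$ removed. The preimage of $X\sm\Sigma$ in $\HH^d$ is $\Wb\Pi^\circ$. Form a space $\mathcal U$ from $W\times\Pi^\circ$ by identifying $(w,v)$ with $(ws,v)$ whenever $v$ lies in the facet $s$. The facets through a point of $\Pi^\circ$ commute, so they generate the same finite group in $W$ as in $\Wb$. Hence $\mathcal U\to\Wb\Pi^\circ$ is a covering with deck group $\ker(W\to\Wb)$.

The set $\Pi^\circ$ and its facets are convex, and any two commuting facets meet in $\Pi^\circ$. It follows that $\mathcal U$ is simply connected; see \cite[\S9.1]{Dav08}. So $\pi_1(X\sm\Sigma)$ is the preimage of $\Lambda_0$ in $W\rtimes A$.
\end{proof}

\begin{proposition}\label{p:spread}
The group $W$ has \textup{(P)}.
\end{proposition}

\begin{proof}
Let $T_0$ consist of the four facets \eqref{e:seed}. Given $T_n$, form $T_{n+1}$ by adding every $s\in S$ that commutes with two non-commuting elements of $T_n$. Let $T=\bigcup T_n$.

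The subgroup of $W$ generated by $T_0$ is a product of two infinite dihedral groups, so it has (P). By Lemma \ref{l:P}(2) and (3), so do the subgroups generated by each $T_n$ and by $T$. It remains to show that $T=S$. We do this in $\HH^d$, using the convex polyhedron $Q=\Wb_T\Pi$.

\smallskip
\emph{Step 1: the axis of every loxodromic element $\gamma\in\Wb_T$ lies in the interior of $Q$.}
The set $Q$ is closed, convex and $\gamma$-invariant, so it contains the axis. If the axis meets $\partial Q$, then it lies in a bounding hyperplane. By (R1), after conjugating $\gamma$ in $\Wb_T$, we may assume that this hyperplane is the mirror of some $s\in S\sm T$.

Only finitely many bounding hyperplanes contain the axis, and $\gamma$ permutes them. So a positive power of $\gamma$ fixes $n_s$. By (R2), applied to $-n_s$, this power lies in the group generated by the elements of $T$ that commute with $s$. It has infinite order, so two of these elements do not commute with each other. Then $s\in T$, a contradiction.

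\smallskip
Call a vertex of $Y$ \emph{good} if it and all its neighbors lie in the interior of $Q$.

\smallskip
\emph{Step 2: the vertex $o$ is good.}
Let $F_i$ be the face of $\Pi$ in which the facets $i^+$ and $i^-$ of $T_0$ meet, and let $P_i\subset\HH^d$ be the subspace that it spans. By Lemma \ref{l:labels}, every other facet meeting $F_i$ commutes with both of these, and so belongs to $T_1$. Hence $F_i$ lies in the interior of $Q$. The reflections in these other facets preserve $P_i$, and the translates of $F_i$ under the group they generate cover $P_i$. So $P_i$ lies in the interior of $Q$.

At $o$, the subspaces $P_1$ and $P_2$ are given by $\theta_1=\theta_2=0$ and $\theta_3=\theta_4=0$. The edges of $Y$ at $o$ follow the coordinate axes, so each lies in $P_1$ or in $P_2$.

\smallskip
\emph{Step 3: every neighbor of a good vertex is good.}
Let $p_0$ be good, let $p_1$ be a neighbor of $p_0$, and let $p_2\neq p_0$ be a neighbor of $p_1$. These are consecutive vertices of a right-angled pentagonal face $p_0p_1p_2p_3p_4$ of $Y$.

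Let $\sigma$ and $\sigma'$ be the reflections in the facets of $Y$ that cut this pentagon orthogonally along $p_1p_2$ and along $p_3p_4$. Their mirrors contain $p_1$ and $p_4$ respectively, and both points are interior to $Q$. So $\sigma,\sigma'\in\Wb_T$ by (R1). The side $p_2p_3$ is the common perpendicular of the two mirrors, so it lies on the axis of $\sigma\sigma'$. By Step 1, $p_2$ is interior to $Q$. Thus $p_1$ is good.

\smallskip
Since the $1$-skeleton of $Y$ is connected, every vertex of $Y$ is interior to $Q$. Every cell contains a vertex. So does every mirror of $B$, because the labels in the diagram of $B$ are odd and so all its reflections are conjugate to $s_1$. By (R1), $T$ contains every facet of $\Pi$ except possibly $c$. This finishes the case $d=4$.

If $d=5$, the family $R$ is infinite, since it is invariant under a group acting cocompactly on $c$. So $B_R$ is infinite. This group is generated by the facets of $\Pi$ that lie in $R$, and a family of pairwise orthogonal hyperplanes is finite. Hence two of these facets do not commute. Both commute with $c$, so $c\in T$.
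\end{proof}

\subsection{Proof of Theorem \ref{t:main}}

\begin{proof}[Proof of Theorem \ref{t:main}]
Bend $X$ along the two books, with any parameter $a>3+2\sqrt2$. By Theorem \ref{t:convex} we obtain a closed properly convex manifold $\O_a/\G_a$.

By Proposition \ref{p:spread} and Lemma \ref{l:P}(2), the group $W\rtimes A$ has (P). So does $\pi_1(X\sm\Sigma)$, by Lemma \ref{l:pi1}, and hence so does $\G_a$, by Proposition \ref{p:double}. Thus no finite index subgroup of $\G_a$ has a non-elementary convergence action. In particular $\G_a$ is not hyperbolic relative to proper subgroups.

By Lemma \ref{l:chamber} and Proposition \ref{p:irreducible}, the domain $\O_a$ is irreducible and not symmetric, $\G_a$ is Zariski dense, and $\PGL(\O_a)$ is countable. A meridian has eigenvalues $1$, $\nu^8$ and $\lambda^8$, so its projective conjugacy class determines $a=\lambda\nu$. A given domain can therefore be equivalent to $\O_a$ for only countably many values of $a$.
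\end{proof}

\begin{proof}[Proof of Corollary \ref{c:boundary}]
Identify two points of $\partial\O$ if every continuous function that is constant on segments takes the same value at both. The quotient $\mathcal K$ is compact, connected and metrizable, and $\G$ acts on it. Suppose that $\mathcal K$ is not a point, so that it is infinite.

We claim that the action is a convergence action. Let $\mathcal C\subset V$ be an open convex cone over $\O$, and let $(\gamma_n)$ be a sequence of distinct elements of $\G$. Represent them by matrices of norm one that preserve $\mathcal C$. After passing to a subsequence, these converge to some $\tau\neq0$ with $\tau(\overline{\mathcal C})\subset\overline{\mathcal C}$.

Since $\G$ acts properly on $\O$, the convex set $\tau(\overline{\mathcal C})$ lies in $\partial\mathcal C$. So it determines a single point $\omega\in\mathcal K$. The kernel of $\tau$ misses $\mathcal C$: if $\tau v=0$ with $v\in\mathcal C$, then $\pm\tau w\in\overline{\mathcal C}$ for all small $w$, which forces $\tau=0$. So the convex set $\ker\tau\cap\overline{\mathcal C}$ determines at most one point of $\mathcal K$. Away from that point, $\gamma_n\to\omega$ locally uniformly. This proves the claim.

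By property (P), the group $\G$ fixes a point of $\mathcal K$. Its preimage $\mathcal Z\subset\partial\O$ is non-empty, closed and $\G$-invariant. Since $\G$ is irreducible, the convex hull of $\mathcal Z$ meets $\O$. It therefore contains an orbit, and equals $\overline\O$ by Section \ref{s:pcg}. So $\mathcal Z$ contains every extreme point of $\overline\O$. Every other point of $\partial\O$ is joined to an extreme point by a segment in $\partial\O$. Hence $\mathcal Z=\partial\O$, a contradiction.
\end{proof}

\end{document}
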